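# Wave maps from the circle are globally controllable in the optimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coron, Krieger and Xiang proved that two homotopic states of the wave maps equation, from the circle to a compact orientable manifold, can be joined by a force acting on an open set $\omega$, in a time that depends on their energy. We show that all homotopic states can be joined in time $T$ if and only if $T$ exceeds the length of the longest gap of $\omega$. This holds for every complete target and every measurable $\omega$ of positive measure, and we also find the sharp condition when $\omega$ moves. For open $\omega$ we describe the reachable set at every time. For compact targets with finite fundamental group, we bound the control polynomially in the energy.

## 1. Introduction

### Setting

Let $N$ be a smooth, connected, complete Riemannian manifold without boundary, of dimension $n\ge1$, isometrically embedded in $\mathbb R^d$. Let $A$ be its second fundamental form and $P(p)$ the orthogonal projection onto $T_pN$. Functions and sets on $\mathbb T=\mathbb R/2\pi\mathbb Z$ are identified with their periodic lifts. We study

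$$\phi_{tt}-\phi_{xx}=A(\phi)(\phi_t,\phi_t)-A(\phi)(\phi_x,\phi_x)+P(\phi)f\qquad\text{on }[0,T]\times\mathbb T. \tag{1.1}$$

Up to the sign of the control $f$, this is the equation of [1]. A *solution* is an $N$-valued map in $C([0,T];H^1)\cap C^1([0,T];L^2)$ that satisfies (1.1) in distributions.

A *state* is a pair $Z=(\varphi,\dot\varphi)$, where $\varphi\in H^1(\mathbb T;N)$ and $\dot\varphi\in L^2$ is tangent to $N$ along $\varphi$. Its energy is $E(Z)=\int_{\mathbb T}(|\varphi'|^2+|\dot\varphi|^2)$. A *homotopy* from $Z_0$ to $Z_1$ is a continuous map $Q:[0,T]\times\mathbb T\to N$ with $Q(0,\cdot)=\varphi_0$ and $Q(T,\cdot)=\varphi_1$. Solutions are continuous, so only homotopic states can be joined.

We call (1.1) *globally controllable from* $G\subset[0,T]\times\mathbb T$ if, for any two homotopic states $Z_0,Z_1$, some $f\in L^2$ vanishing outside $G$ steers $Z_0$ at time $0$ to $Z_1$ at time $T$.

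For a measurable $\omega\subset\mathbb T$ of positive measure, put

$$\ell(\omega)=\max\{|I|:\ I\text{ an interval with }|I\cap\omega|=0\}<2\pi .$$

### Previous results

All the following results concern a fixed open set $\omega$.

- Krieger and Xiang [3] proved controllability for sphere targets below the energy of the first nonconstant closed geodesic.
- Coron, Krieger and Xiang [2] proved global controllability for $S^k$, $k\ge2$, in a time depending on the energy. For $N=S^1$, where the equation reduces to the linear one, they obtained the sharp time $\ell(\omega)$.
- The same authors [1, Theorem 1.1] treated all compact orientable targets: homotopic states of energy less than $M$ can be joined in some time $T(M)$. They obtained a uniform time, $6\pi$, between steady states [1, Proposition 1.5]. They also remark, without proof, that their methods extend to noncompact targets.

To my knowledge, [1] is the strongest previous result; see also the recent account in [4]. Whether the time can be taken uniform, or even optimal, is asked in [2, (Q3)] and again in [1, Further directions (iv)]. These papers leave the question open even for $N=S^2$.

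For the *linear* wave equation, moving control regions are treated in [5], and measurable space-time regions in [6].

### New results

**Theorem 1 (sharp time).** *Let $N$ be complete, let $\omega\subset\mathbb T$ be measurable with $|\omega|>0$, and let $T>0$. Then (1.1) is globally controllable from $[0,T]\times\omega$ if and only if $T>\ell(\omega)$.*

*More generally, let $\xi:[0,T]\to\mathbb R$ have Lipschitz constant $\lambda<1$, with $\xi(0)=0$. Then (1.1) is globally controllable from $G=\{(t,x):x-\xi(t)\in\omega\}$ if and only if*

$$T>\ell(\omega)+|\xi(T)|. \tag{1.2}$$

*If (1.2) holds, the control can be chosen in $C([0,T];L^2(\mathbb T))$. If (1.2) fails, no constant state $(p,0)$ can be steered to a constant state $(p,e)$ with $0\ne e\in T_pN$.*

The optimal time therefore depends neither on the states nor on the target. For a fixed $\omega$, the time $2\pi$ always suffices. The set $\omega$ may be nowhere dense, and $N$ may be noncompact or nonorientable.

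Completeness cannot be dropped. If $N$ is an open Euclidean ball and $\ell(\omega)>0$, a solution with large constant initial velocity leaves $N$ in a region that the control cannot influence.

The second theorem says that, at every time, finite speed of propagation and topology are the only obstructions. It concerns controls compactly supported in $\omega$, the class used in [2, 3]. For $J=[a,b]$ let

$$D(t_0,J)=\{(t,x):\ a+|t-t_0|\le x\le b-|t-t_0|\}.$$

Cauchy data on $\{t_0\}\times J$ determine a unique unforced solution on $D(t_0,J)$, by Lemmas 2.1 and 4.1 below. We call it their *free evolution*.

**Theorem 2 (reachable sets).** *Let $N$ be complete, let $\omega$ be open and nonempty, and let $T>0$ be arbitrary. For two states $Z_0,Z_1$, the following are equivalent.*

1. *Some $L^2$ control with compact support in $[0,T]\times\omega$ steers $Z_0$ to $Z_1$ in time $T$.*
2. *There is a homotopy $Q$ from $Z_0$ to $Z_1$ with the following property. Each component of $\mathbb T\setminus\omega$ of length at least $T$ lies in the interior of a closed arc $J$ such that, for $0\le t\le T$, the map $Q$ equals the free evolution of $Z_0$ on $D(0,J)$ and that of $Z_1$ on $D(T,J)$.*

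Although the time does not depend on the target, the size of the control does.

**Theorem 3 (cost).**

*(a) Let $N$ be compact with finite fundamental group, and assume (1.2). Any two homotopic states of energy at most $M$ can be joined by a control as in Theorem 1 with*

$$\sup_t\|f(t)\|_{L^2(\mathbb T)}\le C(1+M)^{3/2},\qquad C=C(N,\omega,\xi,T).$$

*(b) There are a compact orientable 3-manifold and null-homotopic states $Z_q$, with $E(Z_q)\to\infty$, that have the following property. For each $T>0$ and all large $q$, every control steering $Z_q$ to a constant state in time $T$ satisfies $\|f\|_{L^1_tL^2_x}\ge\exp(\frac14E(Z_q)^{1/2})$, even if $\omega=\mathbb T$.*

The exponent $3/2$ is not claimed to be optimal.

### Method

The proof uses neither damping nor closed geodesics. We cut the circle at density points of $\omega$ into arcs shorter than $T$. Over each arc we construct an unforced wave map that has both the prescribed initial data and the prescribed final data.

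Neighbouring maps disagree along the cuts, and we join them through thin walls made of small characteristic squares. The main step is that a small loop on the boundary of such a square can be filled by a controlled wave map, even when the force is allowed only on a sufficiently dense measurable subset. Across characteristics, only the values of the map need to match.

Several ideas are borrowed. Exchanging the roles of $t$ and $x$ is classical in one-dimensional control; see Zuazua [7] and Li–Yu [8]. The pointwise conservation laws are the basis of the known global Cauchy theory [9, 10]. Inserting a homotopy inside an open control region is an idea of Coron and Xiang, used in [1, §6]. The linear step in Lemma 3.1(c) is an instance of Lions's duality method [11]. All the facts about wave maps that we need are proved below.

## 2. Null coordinates

Put $t=u+v$ and $x=u-v$, so that $\partial_u=\partial_t+\partial_x$ and $\partial_v=\partial_t-\partial_x$. Equation (1.1) becomes

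$$\phi_{uv}=A(\phi)(\phi_u,\phi_v)+P(\phi)f. \tag{2.1}$$

A *rectangle* is a product $R=U\times V$ of compact intervals in the coordinates $(u,v)$. In this sense $D(t_0,J)$ is a square of side $|J|/2$.

Let $X(R)=\{w\in H^1(R):w_{uv}\in L^2(R)\}$, with its natural Hilbert norm. Its elements are exactly the functions

$$w(u,v)=\alpha(u)+\beta(v)+\int_{u_0}^u\!\int_{v_0}^v g,\qquad \alpha\in H^1(U),\ \beta\in H^1(V),\ g\in L^2(R).$$

This formula has the following consequences.

**(X1)** The function $w$ is continuous, and it is $H^1$ on each segment $u=$ const or $v=$ const. For a.e. $u$, the derivative $w_u$ is absolutely continuous in $v$, and symmetrically for $w_v$. Moreover,

$$\|w\|_\infty+\big\|\sup_v|w_u|\big\|_{L^2(U)}+\big\|\sup_u|w_v|\big\|_{L^2(V)}\le C_R\|w\|_X .$$

Hence $\||w_u||z_v|\|_{L^2(R)}\le C_R\|w\|_X\|z\|_X$. By smooth approximation, $X$ is stable under composition with smooth maps, and the chain rule holds.

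**(X2)** On segments $t=$ const, the Cauchy data $(w,w_t)$ lie in $H^1\times L^2$ and depend continuously on $t$. This follows from (X1), dominated convergence and the continuity of translations in $L^2$.

**(X3)** Suppose that $R$ is cut into a finite grid of rectangles, and that $w$ is continuous on $R$ and belongs to $X$ on each piece. Then $w\in X(R)$, and $w_{uv}$ is computed piecewise. Indeed, $w\in H^1(R)$ by continuity. Across an interface $u=$ const, compute $w_{uv}$ as $\partial_v(w_u)$. This derivative is tangent to the interface, so no singular term appears. Across $v=$ const, use $\partial_u(w_v)$.

By (X2), a periodic map that is locally in $X$ and satisfies (2.1) is a solution.

Conversely, let $\phi$ be a solution with $f\in L^2$. The right side of (2.1) is integrable, so $\phi_u$ is absolutely continuous on almost every line $u=$ const, and likewise for $\phi_v$. Since $A$ is normal to $N$, we have $\partial_v|\phi_u|^2=2\langle\phi_u,f\rangle$ and $\partial_u|\phi_v|^2=2\langle\phi_v,f\rangle$. Thus

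$$\big|\partial_v|\phi_u|\big|\le|f|,\qquad \big|\partial_u|\phi_v|\big|\le|f|. \tag{2.2}$$

It follows that $\sup_v|\phi_u|$ and $\sup_u|\phi_v|$ are locally square integrable. The right side of (2.1) is then in $L^2$, and d'Alembert's formula shows that $\phi$ is locally the restriction of a function in $X$.

A *free wave map* is an $N$-valued map, locally in $X$, that satisfies (2.1) with $f=0$. The same computation shows that, for a free wave map on a rectangle,

$$|\phi_u|\text{ does not depend on }v,\qquad |\phi_v|\text{ does not depend on }u. \tag{2.3}$$

**Lemma 2.1 (uniqueness).** *Let $I$ be a compact time interval containing $t_0$. Suppose that two $N$-valued maps of class $X$ solve (2.1) on $D(t_0,J)\cap\{t\in I\}$, with the same $f\in L^2$ and the same Cauchy data on $\{t_0\}\times J$. Then they coincide there.*

*Proof.* Let $w$ be their difference. Let $a(u),b(v)\in L^2$ dominate the $u$- and $v$-derivatives of both maps. Their images are compact, so

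$$|w_{uv}|\le C\big(ab|w|+b|w_u|+a|w_v|+|f||w|\big).$$

Let $\Delta$ be a characteristic triangle in the domain, of height $\varepsilon\le1$, on whose base the Cauchy data of $w$ vanish. Put $\theta=\|w_{uv}\|_{L^1(\Delta)}$. Integrating from the base shows that, on $\Delta$, each of

$$\sup|w|,\qquad \int\sup_v|w_u|\,du,\qquad \int\sup_u|w_v|\,dv$$

is at most $\theta$. Integrating the bound for $|w_{uv}|$ therefore gives $\theta\le C'\varepsilon^{1/2}\theta$, with $C'$ independent of $\Delta$. So $w=0$ on $\Delta$ whenever $\varepsilon$ is below a fixed threshold. Finitely many steps in time, forwards and backwards, prove the lemma. ∎

## 3. Three problems on a small rectangle

The *size* of an $H^1$ path $\gamma:I\to N$ is $|I|^{1/2}\|\gamma'\|_{L^2(I)}$. It is invariant under affine reparametrization. It is at least the length of $\gamma$, with equality for constant speed.

A Borel subset of a rectangle is *thick* if it contains at least three quarters, in measure, of every segment $u=$ const or $v=$ const that crosses the rectangle.

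**Lemma 3.1.** *For each compact $K\subset N$ there are $\eta>0$ and $C$ with the following properties.*

*(a) Suppose that any two adjacent sides of a rectangle carry paths of size at most $\eta$, which have the same value, lying in $K$, at the common corner. Then these paths extend to a free wave map on the rectangle.*

*(b) Suppose that $(\varphi,\dot\varphi)$ are Cauchy data on $\{t_0\}\times J$, with $\varphi(J)\subset K$ and $|J|\int_J(|\varphi'|^2+|\dot\varphi|^2)\le\eta^2$. Then they extend to a free wave map on $D(t_0,J)$.*

*(c) Let $R=U\times V$ be a square of side $r$, and let $G\subset R$ be thick. Let $\gamma:\partial R\to N$ be continuous, of size at most $\eta$ on each side, with corner values in $K$. Then $\gamma$ extends to an $N$-valued $\phi\in X(R)$ that solves (2.1) with a tangent force of the form*

$$f=\mathbf 1_G\,\Theta(u,v)\big(a(u)+b(v)\big),\qquad \|a\|_{L^2(U)}+\|b\|_{L^2(V)}\le Cr^{-3/2}. \tag{3.1}$$

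*Here $a$ and $b$ are $\mathbb R^n$-valued, and $\Theta$ is a continuous matrix function with $|\Theta|\le C$.*

*Proof.* Separate affine changes of $u$ and $v$, including reflections, preserve (2.1) up to a constant factor in $f$. So we work on $S=[0,1]^2$. In (a) the data lie on $\{uv=0\}$, and in (b) on $\{u+v=1\}$.

Use normal coordinates centred at a corner value $p\in K$ of the data. They are defined on a ball whose radius is independent of $p\in K$. On that ball the metric is uniformly comparable to the Euclidean metric, and the Christoffel symbols $\Gamma$ are uniformly bounded in $C^1$. For small $\eta$ the data lie in this ball. In these coordinates (2.1) reads

$$w_{uv}=B(w)+F,\qquad B(w)=-\Gamma(w)(w_u,w_v),$$

where $F$ is the coordinate vector of the force. We have $B(0)=0$. By (X1), for $w,\tilde w$ small in $X(S)$,

$$\|B(w)-B(\tilde w)\|_{L^2}\le C(\|w\|_X+\|\tilde w\|_X)\|w-\tilde w\|_X. \tag{3.2}$$

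*Extension of the data.* In each case there is $z\in X(S)$ that has the prescribed data and satisfies $\|z\|_X\le C\eta$. In (a) and (b), take the linear wave $\alpha(u)+\beta(v)$ with these data. In (c), write $\gamma$ in coordinates and take

$$z=(1-v)\gamma(u,0)+v\gamma(u,1)+(1-u)\beta_0(v)+u\beta_1(v),$$

where $\beta_i(v)=\gamma(i,v)-(1-v)\gamma(i,0)-v\gamma(i,1)$.

*A linear solution operator.* We define a bounded linear map $\mathcal I:L^2(S)\to X(S)$ such that $\mathcal Ig$ has zero data. In (a) and (b), respectively, put

$$\mathcal Ig=\int_0^u\!\int_0^vg(u',v')\,dv'du',\qquad \mathcal Ig=\int_{1-v}^u\int_{1-u'}^vg(u',v')\,dv'du'.$$

In both cases $(\mathcal Ig)_{uv}=g$.

For (c), let $\mathcal V\subset L^2(S;\mathbb R^n)$ be the closed subspace of functions $k=a(u)+b(v)$, and let $\Pi$ be the orthogonal projection onto it. Normalizing $\int_0^1b=0$, we have $\|k\|^2=\|a\|^2+\|b\|^2$. Since $G$ is thick,

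$$\int_{S\setminus G}|k|^2\le2\int_{S\setminus G}\big(|a(u)|^2+|b(v)|^2\big)\le\tfrac12\|k\|^2 .$$

Thus the self-adjoint operator $k\mapsto\Pi(\mathbf 1_Gk)$ on $\mathcal V$ is at least $\frac12$, and it has an inverse of norm at most $2$. For each $g\in L^2$ there is therefore a unique $k_g\in\mathcal V$ with

$$g+\mathbf 1_Gk_g\perp\mathcal V .$$

It depends linearly on $g$ and satisfies $\|k_g\|\le2\|g\|$. Orthogonality to $\mathcal V$ means that $g+\mathbf 1_Gk_g$ has integral zero on almost every segment $u=$ const and almost every segment $v=$ const. Consequently

$$\mathcal Ig=\int_0^u\!\int_0^v(g+\mathbf 1_Gk_g)$$

vanishes on all four sides of $S$. The norm of $\mathcal I$ is bounded independently of $G$.

*The fixed point.* By (3.2), for small $\eta$ the map

$$w\longmapsto z+\mathcal I\big(B(w)-z_{uv}\big)$$

is a contraction of a ball of radius $C\eta$ in $X(S)$. Its fixed point has the prescribed data. In (a) and (b) it solves $w_{uv}=B(w)$. In (c) it solves $w_{uv}=B(w)+\mathbf 1_Gk$, with $k\in\mathcal V$ and $\|k\|\le C\eta$.

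Returning to a square of side $r$ multiplies the force by $r^{-2}$ and one-dimensional $L^2$ norms by $r^{1/2}$. This gives (3.1), with $\Theta$ the differential of $\exp_p$ at $w$. ∎

## 4. Large free wave maps

**Lemma 4.1.**

*(a) Any $H^1$ paths on two adjacent sides of a rectangle, agreeing at the common corner, extend to a free wave map on the rectangle.*

*(b) Let a rectangle be cut into an $m\times m$ grid. Suppose that free wave maps are given on the $m$ pieces along one diagonal, and that they agree at the common corners. Then they extend to a free wave map on the whole rectangle.*

*(c) Any finite-energy Cauchy data on $\{t_0\}\times J$ extend to a free wave map on $D(t_0,J)$.*

*Proof.* (a) Let $K$ be the closed ball about the corner value whose radius is the sum of the lengths of the two paths. It is compact because $N$ is complete. Subdivide both sides into pieces of size at most $\eta(K)$.

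Fill the resulting grid row by row with Lemma 3.1(a), starting at the given corner. By (2.3), each new edge has the same size and length as the edge opposite to it. Hence all edges have size at most $\eta(K)$ and all vertex values lie in $K$, so the construction never stops. By (X3), the result is a free wave map.

(b) Fill the remaining pieces in order of their distance from the diagonal. At each step two adjacent sides are already prescribed, and they agree at their common corner. Apply (a), and finally (X3).

(c) Subdivide $J$ so finely that Lemma 3.1(b) applies to each subinterval, with $K=\varphi(J)$. Then apply (b). ∎

A free wave map $\psi$ on $U\times V$ extends to the plane as $\psi(\pi_Uu,\pi_Vv)$, where $\pi_U,\pi_V$ are the nearest-point projections. The extension is free by (X3), because any $H^1$ function of a single null variable is free. *All free wave maps on the plane below are of this form.* In particular, they have compact image and finite energy on null lines.

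Now fix $\xi$ as in Theorem 1, extended by constants outside $[0,T]$. For a fixed control set, $\xi=0$. Write

$$y=x-\xi(t),\qquad c_y(t)=(t,\,y+\xi(t))\quad(0\le t\le T).$$

Let $Q$ be a homotopy from $Z_0$ to $Z_1$, and let $J$ be a compact interval. We say that a free wave map $\psi$ on the plane *follows $Q$ over $J$* if:

- $\psi$ has the Cauchy data $Z_0$ on $\{0\}\times J$ and $Z_1$ on $\{T\}\times(J+\xi(T))$;
- for each $y\in J$, the paths $\psi\circ c_y$ and $Q\circ c_y$ are homotopic with fixed endpoints.

Given the first condition, the second holds for all $y\in J$ once it holds for one, because $\psi=Q$ on the two segments.

**Lemma 4.2.** *If $|J|+|\xi(T)|<T$, then some free wave map follows $Q$ over $J$.*

*Proof.* Write $J=[a,b]$ and $\zeta=\xi(T)$. In null coordinates,

$$D_0:=D(0,J)=\Big[\frac a2,\frac b2\Big]\times\Big[-\frac b2,-\frac a2\Big],$$

$$D_1:=D(T,J+\zeta)=D_0+\Big(\frac{T+\zeta}2,\frac{T-\zeta}2\Big).$$

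Since $T\pm\zeta>b-a$, these squares are opposite corner pieces of a $3\times3$ grid. The middle piece is a nondegenerate rectangle that touches each of them at one vertex.

On $D_0$ and $D_1$ take the free evolutions of $Z_0$ and $Z_1$. On the middle piece put $\psi(u,v)=\gamma(u)$, where $\gamma$ is any $H^1$ path joining the values at those two vertices. Lemma 4.1(b) completes these three maps to a free wave map, which we extend to the plane. It has the required Cauchy data.

Fix $y\in J$. In the plane, $c_y$ is homotopic with fixed endpoints to a path that runs through $D_0$, then along the diagonal of the middle piece, and then through $D_1$. Hence $\psi\circ c_y$ is homotopic to a concatenation $\alpha*\gamma*\beta$, where $\alpha$ and $\beta$ do not depend on $\gamma$. Choose $\gamma$ to be a shortest constant-speed geodesic in the class of $\alpha^{-1}*(Q\circ c_y)*\beta^{-1}$. ∎

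## 5. Gluing at density points

After changing $\omega$ on a null set, we may assume that it is Borel. Let $G$ be as in Theorem 1.

**Proposition 5.1.** *Let $Q$ be a homotopy from $Z_0$ to $Z_1$. Let $(y_j)_{j\in\mathbb Z}$ be a strictly increasing sequence of density points of $\omega$, with $y_{j+m}=y_j+2\pi$. Suppose that, for some $\delta>0$ and each $j$, a free wave map $\psi_j$ follows $Q$ over $[y_j-\delta,y_{j+1}+\delta]$.*

*Then some $f\in C([0,T];L^2(\mathbb T))$ vanishing outside $G$ steers $Z_0$ to $Z_1$. Its support can be taken arbitrarily close to the curves $y=y_j$.*

*Proof.* We may assume that $\psi_{j+m}(t,x+2\pi)=\psi_j(t,x)$, and we make all later choices periodically as well. Decrease $\delta$ so that $\delta<T$ and $2\delta<\min_j(y_{j+1}-y_j)$. Put $\tau=\delta/5$.

**Step 1: homotopies across the cuts.** The maps $\psi_{j-1}$ and $\psi_j$ have the same Cauchy data on the intervals of radius $\delta$ about both endpoints of $c_{y_j}$. By Lemma 2.1 and the Lipschitz bound on $\xi$,

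$$\psi_{j-1}=\psi_j\quad\text{on}\quad B_j=\{|y-y_j|\le\tau,\ \min(|t|,|t-T|)\le2\tau\}. \tag{5.1}$$

The paths $\psi_{j-1}\circ c_{y_j}$ and $\psi_j\circ c_{y_j}$ are both homotopic to $Q\circ c_{y_j}$, and they coincide on $[0,\tau]\cup[T-\tau,T]$. So their restrictions to $[\tau,T-\tau]$ are homotopic with fixed endpoints. This gives a continuous $H_j:[0,T]\times\mathbb R\to N$ with

$$H_j(t,s)=\begin{cases}\psi_{j-1}(c_{y_j}(t))&\text{if } s\le-1,\\ \psi_j(c_{y_j}(t))&\text{if } s\ge1,\\ \psi_{j-1}(c_{y_j}(t))=\psi_j(c_{y_j}(t))&\text{if } t\le\tau\text{ or }t\ge T-\tau.\end{cases} \tag{5.2}$$

Let $K$ be a compact set containing the images of all the $\psi_j$ and $H_j$, and let $\eta=\eta(K)$. Choose $\Lambda\ge1$ such that, on every null line,

$$\int|\partial_u\psi_j|^2\,du\le\Lambda,\qquad\int|\partial_v\psi_j|^2\,dv\le\Lambda. \tag{5.3}$$

Integrating along two null segments gives

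$$\operatorname{dist}\big(\psi_j(u,v),\psi_j(u',v')\big)\le\sqrt{\Lambda|u-u'|}+\sqrt{\Lambda|v-v'|}. \tag{5.4}$$

The $H_j$ are uniformly continuous. So there is a nondecreasing function $\mu$, with $\mu(0+)=0$, such that

$$\operatorname{dist}\big(H_j(t,s),H_j(t',s')\big)\le\mu\big(\Lambda|t-t'|+|s-s'|\big). \tag{5.5}$$

**Step 2: the grid.** Fix an integer $\kappa\ge1$ with $\mu(3/\kappa)\le\eta/2$. Then choose $r>0$, with $\pi/r$ an integer, so small that $h=(\kappa+2)r$ satisfies

$$h\le\tau,\qquad 2\Lambda r\le1/\kappa,\qquad\sqrt{2\Lambda h}\le\eta/4, \tag{5.6}$$

$$\big|[y_j-h,y_j+h]\setminus\omega\big|\le(1-\lambda)r/4\quad\text{for all }j. \tag{5.7}$$

Condition (5.7) holds for all small $r$, because $\kappa$ is fixed and the $y_j$ are density points.

A *cell* is a closed square of the grid $r\mathbb Z\times r\mathbb Z$, in the coordinates $(u,v)$, that meets the strip $0\le t\le T$. The grid is invariant under $x\mapsto x+2\pi$, and the cells cover a neighbourhood of the strip. Two points of one cell satisfy $|t-t'|+|x-x'|\le2r$. Hence $t$ and $y$ each vary by at most $2r$ on a cell.

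Define the walls

$$W_j=\{\tau\le t\le T-\tau,\ |y-y_j|\le\kappa r\}.$$

Call a cell *active* if it meets some $W_j$, and *passive* otherwise. A cell meeting $W_j$ lies in

$$\{\tau-2r\le t\le T-\tau+2r,\ |y-y_j|\le h\}. \tag{5.8}$$

These sets are pairwise disjoint and contained in $\{0<t<T\}$.

The set $G$ is thick in each active cell. Indeed, parametrize a null segment crossing the cell by $u$ or by $v$. Along it, $y$ is monotone with speed at least $1-\lambda$. By (5.7) and (5.8), the parameters for which $y\notin\omega$ have measure at most $r/4$.

**Step 3: passive cells.** On the union of the passive cells, define

$$\phi=\psi_j\quad\text{where } y_j\le y<y_{j+1}.$$

On each passive cell, $\phi$ coincides with a single $\psi_j$. This is clear if the cell meets no curve $y=y_j$. If it meets such a curve, it does so outside $W_j$, so at a time in $[-2r,\tau)$ or $(T-\tau,T+2r]$. The cell then lies in $B_j$, and (5.1) applies.

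Thus $\phi$ is continuous on the union of the passive cells and free on each of them. By (5.3) and (5.6), their edges have size at most $\sqrt{\Lambda r}\le\eta$.

**Step 4: vertices and edges of active cells.** For a vertex $p$ of a cell meeting $W_j$, with coordinates $(t,y)$, put

$$\widehat H(p)=H_j\Big(t,\frac{y-y_j}{\kappa r}\Big).$$

If $p$ belongs to no passive cell, define $\phi(p)=\widehat H(p)$.

If $p$ belongs to a passive cell, then $\phi(p)=\psi_i(c_y(t))$ is already defined, with $i=j-1$ if $y<y_j$ and $i=j$ otherwise. In this case $p\notin W_j$, so (5.2) gives $\widehat H(p)=\psi_i(c_{y_j}(t))$.

In both cases $\phi(p)\in K$, and by (5.4) and (5.6),

$$\operatorname{dist}(\phi(p),\widehat H(p))\le\sqrt{2\Lambda h}\le\eta/4 .$$

By (5.5), two vertices $p,p'$ of an active cell therefore satisfy

$$\operatorname{dist}(\phi(p),\phi(p'))\le\eta/2+\mu(2\Lambda r+2/\kappa)\le\eta .$$

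On each edge shared by two active cells, let $\phi$ be a constant-speed minimizing geodesic between the values at its endpoints. Every other edge of an active cell belongs to a passive cell. The boundary of each active cell now carries a continuous loop whose four sides have size at most $\eta$.

**Step 5: filling.** Fill each active cell using Lemma 3.1(c), and put $f=0$ on the passive cells. The resulting periodic map $\phi$ is continuous and belongs to $X$ on each cell. By (X3), it is locally in $X$ and solves (2.1), with no additional force on the grid lines. By (X2), it is a solution of (1.1).

Only passive cells meet $t=0$ and $t=T$. So the initial and final states of $\phi$ are $Z_0$ and $Z_1$. The force vanishes outside $G$ and outside the sets (5.8), and $h$ can be taken arbitrarily small.

Modulo periodicity, $f$ is a finite sum of terms of the form (3.1), one for each active cell $R$. Extend $a$ and $b$ by zero. Then

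$$t\mapsto a\Big(\frac{t+\cdot}2\Big)+b\Big(\frac{t-\cdot}2\Big)$$

is continuous in $L^2_x$. The remaining factor, $\mathbf 1_\omega(x-\xi(t))\,\mathbf 1_R\,\Theta$, is bounded and depends continuously on $t$ for convergence in measure. Hence $f\in C([0,T];L^2)$. ∎

We record the size of this control. Comparing areas in (5.8) shows that at most $4(\kappa+2)$ active cells per wall meet a given line $t=$ const. So (3.1) gives

$$\sup_t\|f(t)\|_{L^2(\mathbb T)}\le C_K\,(m\kappa)^{1/2}\,r^{-3/2}. \tag{5.9}$$

## 6. Proof of Theorem 1

**Sufficiency.** Write $\ell=\ell(\omega)$, and choose $L$ with $\ell<L<T-|\xi(T)|$. Every interval longer than $\ell$ meets $\omega$ in positive measure, so it contains a density point that belongs to $\omega$.

Start from such a point $y_0$. As long as $y_0+2\pi-y_j>L$, choose another such point

$$y_{j+1}\in\big[y_j+\tfrac12(L-\ell),\ y_j+L\big].$$

This process stops after finitely many steps. Append $y_m=y_0+2\pi$ and extend periodically. Then $y_{j+1}-y_j\le L$ for all $j$.

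Choose $\delta>0$ with $L+2\delta+|\xi(T)|<T$. Given any homotopy $Q$ from $Z_0$ to $Z_1$, Lemma 4.2 provides a free wave map following $Q$ over each $[y_j-\delta,y_{j+1}+\delta]$. Proposition 5.1 then gives the control.

**Necessity.** Suppose that (1.2) fails. Reflecting $x$ if necessary, assume $\xi(T)\ge0$. Then $L=T-\xi(T)$ satisfies $0<L\le\ell$, so $|\omega\cap[a,a+L]|=0$ for some $a$.

For $0<s<1$, consider the ray $x=a+s+t$, $0\le t\le T$. Along it $v$ is constant, and $y$ increases from $a+s$ to $a+s+L$ with speed at least $1-\lambda$. The ray therefore spends time at most $s/(1-\lambda)$ in $G$.

Suppose that a control $f\in L^2$ vanishing outside $G$ steers $(p,0)$ to $(p,e)$. Then $\phi_v=0$ at $t=0$ and $\phi_v=e$ at $t=T$. By (2.2) and the Cauchy–Schwarz inequality, for almost every $s$,

$$|e|^2\le\frac{s}{1-\lambda}\int_0^T|f(t,a+s+t)|^2\,dt .$$

Dividing by $s$ and integrating gives $\|f\|_{L^2}^2\ge(1-\lambda)|e|^2\int_0^1ds/s$. This is impossible if $e\neq0$. The two states are homotopic, so global controllability fails. ∎

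## 7. Proof of Theorem 2

Here $\xi=0$. Call a component of $\mathbb T\setminus\omega$ *long* if its length is at least $T$. There are finitely many long components.

**(1) implies (2).** The control vanishes on $[0,T]\times J$ for a slightly enlarged arc $J$ around each long component. Take $Q=\phi$ and apply Lemma 2.1.

**(2) implies (1).** Let $J=[a,b]$ be the arc attached to a long component, so that $b-a>T$. We first construct a free wave map following $Q$ over $J$.

The squares $D(0,J)$ and $D(T,J)$ intersect in the square

$$D'=D\big(T/2,\,[a+T/2,\,b-T/2]\big).$$

The two free evolutions both equal $Q$ on $D'\cap\{0\le t\le T\}$. So they have the same Cauchy data at $t=T/2$ in $D'$, and they agree on $D'$ by Lemma 2.1.

The two squares cover seven pieces of a $3\times3$ grid whose middle piece is $D'$. Fill the other two pieces with Lemma 4.1(a), and extend to the plane. The resulting free wave map has the required Cauchy data. It equals $Q$ on the segment $[0,T]\times\{(a+b)/2\}$, which lies in the union of the two squares. Hence it follows $Q$ over $J$.

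Next we choose the cuts. Enlarge each long component slightly, to an arc with endpoints in $\omega$ that lies in the interior of its $J$. Do this so that the enlarged arcs are disjoint.

All other components have length at most some $\ell'<T$, because only finitely many are longer than $T/2$. As in Section 6, we can therefore cut the rest of the circle at points of $\omega$ into arcs shorter than $T$. Lemma 4.2 applies to slight enlargements of these arcs.

The hypotheses of Proposition 5.1 now hold. All cuts lie in the open set $\omega$, so the control can be taken with compact support in $[0,T]\times\omega$. ∎

## 8. Proof of Theorem 3

**(a)** We follow the proof of Theorem 1 and track the dependence on $M$. The points $y_j$ and the numbers $m,\delta,\tau$ do not depend on the states. We take $K=N$, so neither does $\eta$.

The universal cover $\widetilde N$ is compact. Hence the geodesic $\gamma$ in Lemma 4.2 has length at most $\operatorname{diam}\widetilde N$. By (2.3), each integral in (5.3) is the sum of the contributions of the three diagonal pieces in that lemma. Thus (5.3) holds with $\Lambda=C(1+M)$.

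It remains to obtain (5.5) with $\mu$ independent of $M$. We use the following fact.

> Every equicontinuous family of maps $\partial[0,1]^2\to\widetilde N$ has an equicontinuous family of extensions to $[0,1]^2$.

To prove it, use the Arzelà–Ascoli theorem to choose finitely many members such that every member is uniformly within half the injectivity radius of one of them. Extend the chosen maps continuously, which is possible since $\widetilde N$ is simply connected. For any other member, use the extension of a nearby chosen map on a smaller concentric square, and fill the collar with minimizing geodesics. These geodesics depend smoothly on their endpoints, so the extensions are equicontinuous.

Now restrict $\psi_{j-1}\circ c_{y_j}$ and $\psi_j\circ c_{y_j}$ to $[\tau,T-\tau]$, and lift them to paths in $\widetilde N$ with common endpoints. Estimate (5.4) also holds for the lifts, since it was proved by bounding lengths of paths.

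Cut $[\tau,T-\tau]$ into $\lceil\Lambda\rceil$ equal intervals. At each endpoint of these intervals, join the two lifts by a minimizing geodesic parametrized by $s\in[-1,1]$. The first and last of these geodesics are constant.

This prescribes a map on the boundary of each of the $\lceil\Lambda\rceil$ pieces of $[\tau,T-\tau]\times[-1,1]$. Rescale each piece to the unit square. By (5.4), the boundary maps are then $\frac12$-Hölder, with a constant independent of $M$ and of the states. Fill the pieces using the fact above, project to $N$, and extend by (5.2). This gives (5.5) with $\mu$ independent of $M$ and of the states.

Consequently $\kappa$ is independent of $M$, and (5.6) and (5.7) hold whenever $r\le c/\Lambda$, for some $c=c(N,\omega,\xi,T)>0$. Taking $r$ comparable to $1/\Lambda$ in (5.9) proves (a).

**(b)** We use the well-known exponential isoperimetry of Sol geometry; see [12, Chapter 8]. Let $N$ be a compact orientable quotient of $\mathbb R^3$ with the metric

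$$e^{2z_3}dz_1^2+e^{-2z_3}dz_2^2+dz_3^2 .$$

A torus bundle with hyperbolic monodromy in $SL_2(\mathbb Z)$ is an example. The form $dz_1\wedge dz_2$ has norm one.

For $q\in\mathbb N$, consider the following loop in $\mathbb R^3$, which projects to the boundary of $[0,e^q]^2$ in the $(z_1,z_2)$-plane. It traverses the $z_1$-sides at height $z_3=-q$ and the $z_2$-sides at height $z_3=q$, and joins them by vertical segments. Its length is $8q+4$.

Parametrize this loop by $\mathbb T$ at constant speed, project it to $N$, and give it zero velocity. The resulting state $Z_q$ is null-homotopic, and $E(Z_q)=(8q+4)^2/2\pi$.

Let $\phi$ be a solution from $Z_q$ to a constant state, and let $E(t)$ be its energy. We have $|\phi_u|^2+|\phi_v|^2=2(|\phi_t|^2+|\phi_x|^2)$. So (2.2) and Minkowski's inequality give

$$E(t)^{1/2}\le E(Z_q)^{1/2}+\|f\|_{L^1_tL^2_x}.$$

The map $\phi$ lifts to $\tilde\phi:[0,T]\times\mathbb T\to\mathbb R^3$. Stokes' formula, justified by mollifying the coordinates of $\tilde\phi$, gives

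$$e^{2q}=\Big|\int\tilde\phi^*(dz_1\wedge dz_2)\Big|\le\int_0^T\!\!\int_{\mathbb T}|\phi_t||\phi_x|\le\frac T2\Big(E(Z_q)^{1/2}+\|f\|_{L^1_tL^2_x}\Big)^2 .$$

Hence $\|f\|_{L^1_tL^2_x}\ge\sqrt{2/T}\,e^q-E(Z_q)^{1/2}$. Since $q/E(Z_q)^{1/2}\to\sqrt{2\pi}/8>1/4$, part (b) follows. ∎
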